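\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\title{Optimal Quantum Streaming Bounds for $F_2$ Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The AMS sketch estimates the second frequency moment ($F_2$) of a stream with $O\left(\frac{1}{\eps^2}\log\frac1\delta\right)$ counters of $O(\log n)$ bits each. Braverman and Zamir [STOC 2025] and Swartworth, Woodruff, and Zhou [2026] showed that classical algorithms must pay the product of these two factors, even on insertion-only streams.

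We show that quantum algorithms pay only their sum. The one-pass quantum space complexity of $(1\pm\eps)$-approximating $F_2$ on worst-case insertion-only streams, with failure probability $\delta$, is $\Theta\left(\frac{1}{\eps^2}\log\frac1\delta+\log n\right)$. With public randomness it is $\Theta\left(\frac{1}{\eps^2}\log\frac1\delta+\log\log n\right)$, which for small constant $\eps$ and $\delta$ is exponentially less than the classical space. The main difficulty is to follow the growth of $F_2$ without disturbing the memory. For this we construct \emph{quantum alarms}, compressed counters that accept arbitrarily small increments and can be compared with a threshold after every update.

The same algorithm estimates join sizes and gives optimal space for $\ell_2$ point queries. We also show that the advantage disappears when deletions are allowed.
\end{abstract}

\section{Introduction}

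A streaming algorithm reads a long sequence of items once and retains only a short summary of it. The items come from a universe $[n]$ and define a frequency vector $f$, where $f_i$ counts the occurrences of $i$. We assume throughout that the stream has length at most $m=n^{c}$, for a fixed constant $c\ge2$. The standard test case for the model is the second frequency moment $F_2=\sum_if_i^2$. It is the size of a self-join and the squared Euclidean norm of $f$, and sketches for it underlie algorithms for join sizes and heavy hitters.

Alon, Matias, and Szegedy~\cite{AMS99} showed how to approximate $F_2$ within a factor $1\pm\eps$, with probability $1-\delta$, in $O\left(\frac1{\eps^2}\log\frac1\delta\log n\right)$ bits. For almost thirty years it was not known whether the last factor, the length of a counter, is needed for streams without deletions. Braverman and Zamir~\cite{BZ25} proved that it is, with a lower bound of $\Omega\left(\frac1{\eps^2}\log(\eps^2N)\right)$ for streams of length $N$ over a universe of size $\mathrm{poly}(N)$. Swartworth, Woodruff, and Zhou~\cite{SWZ26} added the dependence on $\delta$, obtaining $\Omega\left(\frac1{\eps^2}\log\frac1\delta\log\frac{\eps\sqrt n}{\log(1/\delta)}\right)$. Outside extreme ranges of the parameters, then, no classical algorithm improves on the AMS sketch.

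These lower bounds assume that the memory is classical. Quantum memory is known to help in one pass for graph problems such as triangle counting~\cite{Kal21} and maximum directed cut~\cite{KPV24}. For frequency moments, the quantum algorithms of Montanaro~\cite{Mon16} and of Hamoudi and Magniez~\cite{HM19} obtain their advantage from making many passes; Montanaro's algorithm for $F_2$ makes about $1/\eps$ of them. We are not aware of an earlier one-pass algorithm that beats the classical space bound for $F_2$.

Our main result gives such an algorithm and shows that it is optimal. Classical bits are counted as qubits in all of our bounds.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Let $\eps,\delta\in(0,1/200]$ satisfy $\frac1{\eps^2}\log\frac1\delta\le n$. The number of qubits necessary and sufficient for a one-pass algorithm to output $\hat F_2$ with $\Pr[|\hat F_2-F_2|\le\eps F_2]\ge1-\delta$ on every insertion-only stream is
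\[\Theta\left(\frac1{\eps^2}\log\frac1\delta+\log n\right).\]
\end{restatable}

For example, constant $\eps$ and $\delta=1/n$ require $\Theta(\log^2n)$ bits by~\cite{SWZ26}, but only $\Theta(\log n)$ qubits. The theorem also shows that no lower bound method that remains valid for quantum memory can prove the results of~\cite{BZ25,SWZ26}.

The additive $\log n$ term can be reduced if the algorithm has free access to a random string, such as a shared hash function. The separation then becomes exponential.

\begin{theorem}[Public randomness]\label{thm:public}
With public randomness, the space complexity in Theorem~\ref{thm:main} is
\[\Theta\left(\frac1{\eps^2}\log\frac1\delta+\log\log n\right).\]
In particular, for sufficiently small constants $\eps$ and $\delta$, it is $\Theta(\log\log n)$ qubits, while classical algorithms with public randomness need $\Omega(\log n)$ bits.
\end{theorem}

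At the end of the stream, our algorithm measures its memory and holds a classical summary. This summary can be reused for other queries.

\begin{theorem}[Inner products and point queries]\label{thm:ip}
Within the space bounds of Theorems~\ref{thm:main} and~\ref{thm:public}, one can compute a classical summary of $f$ with the following property. For each fixed $v\in\R^n$, the summary yields $\ip fv\pm\eps\|f\|_2\|v\|_2$ with probability $1-\delta$. The vector $v$ may be given explicitly, or as the summary of a second stream computed with the same seed. Consequently, $O\left(\frac1{\eps^2}\log\frac n\delta\right)$ qubits suffice to estimate all $f_i$ simultaneously to within $\eps\|f\|_2$. This is optimal for $n^{-0.49}\le\eps\le1/200$ and $1/\mathrm{poly}(n)\le\delta\le1/200$.
\end{theorem}

This solves the $\ell_2$ heavy hitters problem with high probability in $O\left(\frac1{\eps^2}\log n\right)$ qubits. For comparison, BPTree~\cite{BCI17} uses $O\left(\frac1{\eps^2}\log\frac1\eps\log n\right)$ bits at constant failure probability.

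Finally, a direct adaptation of the classical turnstile lower bounds~\cite{KNW10,JW13} shows that the restriction to insertions is needed.

\begin{theorem}[Streams with deletions]\label{thm:turnstile}
Let $\eps,\delta\in(0,1/200]$ satisfy $\frac1{\eps^2}\log\frac1\delta\le\frac{n}{\log n}$. If items may also be deleted, the quantum space complexity is $\Theta\left(\frac1{\eps^2}\log\frac1\delta\log n\right)$, with or without public randomness.
\end{theorem}

Thus deletions, which cost a classical $F_2$ algorithm only a constant factor, can cost a quantum algorithm a factor of $\log n$. Our results concern the memory kept between updates, as do the classical lower bounds. We assume noiseless operations and do not bound the time per update.

\section{Background and Technical Overview}

An AMS counter stores $\ip gf$ for a random vector $g$ whose entries have unit variance. Its value is of order $\|f\|_2$, and only its leading bits matter in the end. But one update changes it by about $1$, so it is unclear how to maintain the leading bits without the others.

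\paragraph{Why Classical Counters Are Long.}
Suppose that we randomly round the counter to a multiple of $h\gg1$ after each update. Each rounding adds variance about $h$. On a stream of distinct items, the total is about $hF_2$, which overwhelms the signal. The proofs in~\cite{BZ25,SWZ26}, like the lower bound for the coin problem~\cite{BGW20}, show that no classical method avoids this loss. At each of $\Theta(\log n)$ time scales, they bound from below the information that the current memory has about recent updates, conditioned on an earlier memory state. An earlier quantum state cannot be copied, so this conditioning is no longer available.

\paragraph{Counting in a Phase.}
Suppose first that we know a number $W=\Theta(\|f\|_2)$. Prepare the qubit $(\ket0+\ket1)/\sqrt2$, and on item $a$ multiply the amplitude of $\ket1$ by $e^{ig_a/W}$. The rotations add exactly, and a final measurement gives a sign with mean $\cos(\ip gf/W)$. For Gaussian $g$ this averages to $e^{-F_2/(2W^2)}$. Hence $O\left(\frac1{\eps^2}\log\frac1\delta\right)$ such qubits suffice.

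Both ingredients of this step are known. Accumulating small rotations is a standard device in quantum automata~\cite{AF98}. Aaronson and Drucker~\cite{AD11} use it to detect a tiny coin bias, and it also underlies the quantum stopwatch~\cite{YCH18} and quantum oracle sketching~\cite{ZZN26}. Estimating a norm from an average of cosines is due to Kane, Nelson, and Woodruff~\cite{KNW10}.

\paragraph{The Barrier of an Unknown Scale.}
We do not know $W$, and trying all powers of two restores the factor $\log n$. Tracking $F_2$ classically, even to a small constant accuracy, already costs $\log\frac1\delta\log n$ bits. We therefore need a quantum tracker, and it must decide when to measure. The value of $F_2$ can double within $\sqrt{F_2}$ updates, or it can take $F_2$ updates. Rare measurements miss the first case. Frequent measurements of a slowly rotating qubit keep resetting it, and so miss the second.

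\paragraph{Our Contributions: Quantum Alarms.}
We store a counter as a uniform superposition over a short arc of a circle. An update rotates the arc, and a test measures whether the position lies in a fixed window. This behaves exactly like a classical counter with a random initial offset, so tests cannot hold it back. After any number of tests, the surviving state is still the indicator function of an arc. Its Fourier coefficients decay like $1/|p|$, so its frequency $p$ typically takes $O(1)$ bits to describe. In the spirit of Schumacher compression~\cite{Sch95}, we store $K$ such counters through $T$ tests in $O(K+\log T)$ qubits. Taking $T=m$ is enough for Theorem~\ref{thm:main}.

For Theorem~\ref{thm:public} we cannot afford $\log m$ qubits. Here we use a second alarm, with a Gaussian wave packet and a smooth window. Its state remains bounded and analytic in a strip, and so stays within $1/\mathrm{poly}(m)$ of a space of dimension $O(\log^2m)$. A few of these alarms form a coarse clock, which reduces the number of tests of the first kind to $\mathrm{polylog}(m)$. Related ideas appear in the quantum clocks of Woods et al.~\cite{WSP22}, where a Gaussian packet meets a smooth absorbing potential, and in the gentle measurements of Aaronson and Rothblum~\cite{AR19}, which add noise in superposition.

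\paragraph{Putting It Together: Epochs and Fingerprints.}
The alarms divide the stream into epochs whose norms grow geometrically. In each epoch we run the phase counters at the appropriate scale, and at its end we measure them to obtain a classical fingerprint. All epochs use the same vectors $g$, so two fingerprints reveal the inner product of their epochs. Older epochs contribute less to $F_2$ and need less accuracy, as in the difference estimators of Woodruff and Zhou~\cite{WZ21}. We shorten their fingerprints geometrically, so that together they take a constant times the space of one.

\section{Preliminaries}

Logarithms are to base $2$ unless written $\ln$. We write $\|\cdot\|$ for the Euclidean norm, $\|\cdot\|_1$ for the trace norm, and
\[k:=\frac1{\eps^2}\log\frac1\delta.\]
Since $m$ is only an upper bound on the stream length, we may assume that it exceeds any fixed constant. Let $f^{(t)}$ be the frequency vector of the first $t$ items. For an insertion-only stream and $s\le t$, both $f^{(s)}$ and $f^{(t)}-f^{(s)}$ are nonnegative, so
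\begin{equation}\label{eq:super}
\|f^{(t)}\|^2\ge\|f^{(s)}\|^2+\|f^{(t)}-f^{(s)}\|^2.
\end{equation}

\subsection{The Quantum Streaming Model}

\begin{definition}[Quantum Streaming Algorithm]
An algorithm with space $S$ holds a register of $S$ qubits. For each update, it applies to the register a quantum channel that depends on the update. At the end it measures the register to produce its output. The stream is classical and is fixed in advance. With \emph{public randomness}, all operations may also depend on a random string that is not charged to the space. Otherwise, any random seed must be stored in the register.
\end{definition}

Our lower bounds also allow the channels to depend on the position in the stream.

\subsection{Quantum Information Theory}

\begin{lemma}[Gentle Measurement, see~\cite{Wil17}]\label{lem:gentle}
If $\rho$ is a state and $P$ is a projector with $\tr(P\rho)\ge1-\gamma$, then $\|P\rho P-\rho\|_1\le2\sqrt\gamma$.
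\end{lemma}

\begin{lemma}[Quantum Union Bound~\cite{Gao15}]\label{lem:union}
Let $P_1,\dots,P_N$ be projectors with $\tr(P_j\rho)\ge1-\gamma_j$. If the measurements $\{P_j,I-P_j\}$ are applied to $\rho$ in sequence, then all of them return $P_j$ with probability at least $1-4\sum_j\gamma_j$.
\end{lemma}

The next statement is a standard form of Nayak's bound~\cite{Nay99}.

\begin{lemma}[Random Access Codes]\label{lem:rac}
Let $X_1,\dots,X_N$ be independent and uniform on sets of size $2^b$. Let $M$ be an $S$-qubit encoding of them, which may depend on an independent public string. If each $X_j$ can be recovered with error probability at most $1/10$ from $M$, $X_{<j}$, and the public string, then $S\ge N(0.9b-1)$.
\end{lemma}
\begin{proof}
Fix the public string, and let $p_j$ be the resulting error probability for $X_j$. Since $X$ is classical, $S\ge I(X;M)=\sum_jI(X_j;M,X_{<j})$. By data processing and Fano's inequality, the $j$-th term is at least $(1-p_j)b-1$. Now average over the public string.
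\end{proof}

\subsection{Sketching Primitives and Probabilistic Tools}

We use the following substitute for a Gaussian vector, which has a short seed.

\begin{definition}[The Distribution $\mathcal G_B$]
Let $\sigma:[B]\times[n]\to\{\pm1\}$ be $4$-wise independent, and let $\tau_1,\dots,\tau_B$ be independent uniform signs. Then $\mathcal G_B$ is the distribution of the vector $g\in\R^n$ with $g_a=B^{-1/2}\sum_{b}\tau_b\,\sigma(b,a)$. Its seed has $B+O(\log(Bn))$ bits.
\end{definition}

\begin{lemma}\label{lem:gauss}
For $g\sim\mathcal G_B$ and every $u\in\R^n$,
\[\E\ip gu^4\le3\|u\|^4\qquad\text{and}\qquad\left|\E\cos\ip gu-e^{-\|u\|^2/2}\right|\le\frac{\|u\|^4}{B}.\]
\end{lemma}
\begin{proof}
Given $\tau$, the variable $\ip gu$ is a sum of $4$-wise independent signs whose coefficient vector has norm $\|u\|$. This gives the first bound.

For the second, let $y_b=B^{-1/2}\sum_a\sigma(b,a)u_a$ and $Y=\sum_by_b^2$. Averaging over $\tau$ gives $\E_\tau\cos\ip gu=\prod_b\cos y_b$. Both $\cos y$ and $e^{-y^2/2}$ lie between $1-y^2/2$ and $1-y^2/2+y^4/8$, and both have absolute value at most $1$. Hence
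\[\E\Big|\prod_b\cos y_b-e^{-Y/2}\Big|\le\frac18\sum_b\E y_b^4\le\frac{3\|u\|^4}{8B}.\]
By $4$-wise independence, $\E Y=\|u\|^2$ and $\mathrm{Var}(Y)\le2\|u\|^4/B$. The second derivative of $e^{-x/2}$ lies in $[0,1/4]$ for $x\ge0$. Taylor's theorem therefore gives $|\E e^{-Y/2}-e^{-\|u\|^2/2}|\le\mathrm{Var}(Y)/8\le\|u\|^4/(4B)$.
\end{proof}

\begin{lemma}[Expander Chernoff Bound~\cite{Gil98,Hea08}]\label{lem:walk}
For every $r$, there is an explicit constant-degree graph on $\{0,1\}^r$ with the following property. If $s_1,\dots,s_N$ is a random walk from a uniform vertex, then for every $\phi:\{0,1\}^r\to[-1,1]$ and $\theta>0$,
\[\Pr\Big[\Big|\frac1N\sum_j\phi(s_j)-\E\phi\Big|>\theta\Big]\le2e^{-\Omega(\theta^2N)}.\]
\end{lemma}

A \emph{$\mathcal G_B$-walk} of length $N$ is a sequence of vectors $g^1,\dots,g^N$ whose seeds form such a walk. It is stored in $O(B+\log n+N)$ bits, and each of its prefixes is again a $\mathcal G_B$-walk.

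We also need a maximal inequality of the kind used in~\cite{BCIW16,BCI17}. We include the short chaining proof.

\begin{lemma}[Maximal Inequality]\label{lem:max}
Let $g$ be a standard Gaussian vector or a sample from $\mathcal G_B$. For every insertion-only stream, time $t$, and $\lambda>0$,
\[\Pr\Big[\max_{s\le t}|\ip g{f^{(s)}}|>\lambda\Big]\le\left(\frac{14\|f^{(t)}\|}{\lambda}\right)^4.\]
\end{lemma}
\begin{proof}
Assume $t\ge1$ and let $F=\|f^{(t)}\|^2$. For $j\ge0$, divide $[0,2F)$ into $2^j$ equal half-open intervals. Let $\pi_j(s)$ be the first time whose squared norm lies in the same interval as $\|f^{(s)}\|^2$. Then $\pi_0(s)=0$, and $\pi_j(s)=s$ for large $j$, since the norms strictly increase. Thus $f^{(s)}$ is the sum over $j\ge1$ of the vectors $f^{(\pi_j(s))}-f^{(\pi_{j-1}(s))}$.

For fixed $j$ there are at most $2^j$ such vectors, each of squared norm at most $4F2^{-j}$ by~\eqref{eq:super}. Since $\E\ip gu^4\le3\|u\|^4$, the largest of their inner products with $g$, in absolute value, has $L_4$ norm at most $(48F^22^{-j})^{1/4}$. These bounds sum to at most $14\sqrt F$. Markov's inequality completes the proof.
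\end{proof}

\section{Insertion-Only Algorithms for \texorpdfstring{$F_2$}{F2} Estimation}\label{sec:upper}

This section proves the upper bounds in Theorems~\ref{thm:main}, \ref{thm:public}, and~\ref{thm:ip}. We construct the two alarms, use them to detect when the norm of a stream reaches a given scale, and then give the estimator.

\thmmain*

\subsection{Quantum Alarms}

Each alarm is first described in an infinite-dimensional space, where it is easy to analyze. We then show that a fixed finite-dimensional subspace suffices.

\subsubsection{A Bank of Alarms}

Let $\T=\R/2\pi\mathbb Z$, let $|y|_\T$ denote the distance from $y$ to $0$ in $\T$, and fix $\alpha=1/25$.

\begin{definition}[Alarm Bank]
A bank of $K$ alarms follows a vector $y\in\T^K$, initially zero, under two operations. A \emph{shift} adds a given vector to $y$. At a \emph{test}, some alarms may \emph{ring}; each alarm rings at most once. A run is \emph{correct} if, for every test and every $j\in[K]$:
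\begin{enumerate}
\item if $|y_j|_\T\le\alpha$, then alarm $j$ does not ring at this test;
\item if $|y_j|_\T>3\alpha$, then alarm $j$ rings at this test or has already rung.
\end{enumerate}
\end{definition}

\begin{lemma}[Compressed Alarm Bank]\label{lem:bank}
For all $K,T\ge1$ and $\eta\in(0,1/2]$, there is a bank of $K$ alarms using $O(K+\log(T/\eta))$ qubits with the following guarantee. On every fixed sequence of operations with at most $T$ tests and any number of shifts, the run is correct with probability at least $1-\eta$.
\end{lemma}
\begin{proof}
We define an ideal bank that is always correct, and then compress it.

\paragraph{Step 1: The ideal bank.}
Each alarm has state space $L^2(\T)\oplus\mathbb C\ket\bot$ and starts in the state $(2\alpha)^{-1/2}\mathbf 1_{[-\alpha,\alpha]}$. A shift translates functions in $L^2(\T)$ by the corresponding increment and fixes $\ket\bot$. A test applies to each alarm the projective measurement onto three subspaces: the functions supported in $[-2\alpha,2\alpha]$, the functions supported outside it, and $\mathbb C\ket\bot$. On the second outcome, the alarm rings and is reset to $\ket\bot$.

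We claim that at all times, averaged over past outcomes, alarm $j$ is in a state
\begin{equation}\label{eq:arc}
\ket\psi\bra\psi+(1-\|\psi\|^2)\ket\bot\bra\bot,\qquad\psi=(2\alpha)^{-1/2}\mathbf 1_A,
\end{equation}
where $A$ is a possibly empty arc inside $y_j+[-\alpha,\alpha]$. A shift translates $A$. A test replaces $A$ by $A\cap[-2\alpha,2\alpha]$, which is an arc because $6\alpha<2\pi$. This proves the claim. If $|y_j|_\T\le\alpha$, the test leaves $A$ unchanged, and if $|y_j|_\T>3\alpha$, it makes $A$ empty. So the ideal run is correct with probability $1$.

\paragraph{Step 2: A small subspace.}
Use the orthonormal basis consisting of $\ket\bot$ and the functions $e_p(u)=e^{ipu}/\sqrt{2\pi}$ for $p\in\mathbb Z$. Give the labels the weights $w(\bot)=1$ and $w(p)=1+|p|$. Set
\[\gamma=\left(\frac{\eta}{3(T+1)}\right)^2,\qquad H=\frac{64^{2K}}{\gamma^2}.\]
Let $V$ be spanned by the product basis states whose labels satisfy $\prod_{j=1}^Kw(p_j)\le H$. The sum of $w^{-2}$ over all labels is $\pi^2/3<4$. Therefore
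\[\dim V\le\sum_{p_1,\dots,p_K}\frac{H^2}{\prod_jw(p_j)^2}\le H^24^K,\]
and $V$ fits in $O(K+\log(T/\eta))$ qubits.

For $\psi$ as in~\eqref{eq:arc} and $p\ne0$, we have $|\int_Ae^{ipu}\,du|\le2/|p|$, and so $|\ip{e_p}\psi|^2\le\frac1{\pi\alpha p^2}\le\frac8{p^2}$. If the state~\eqref{eq:arc} is measured in our basis, the weight of the outcome thus satisfies
\[\E\sqrt w\le1+16\sum_{p\ge1}\frac{\sqrt{2p}}{p^2}<64.\]
The ideal alarms evolve independently, so their averaged joint state is a product of states of the form~\eqref{eq:arc}. By Markov's inequality, at any given time it has weight at most $64^K/\sqrt H=\gamma$ outside $V$.

\paragraph{Step 3: The compressed bank.}
Let $\mathcal C$ be the channel that measures whether the register lies in $V$ and, if it does not, replaces it by a fixed state of $V$. The actual bank applies $\mathcal C$ after the initial preparation and after each test. Shifts are diagonal in our basis, so they preserve $V$ and need no correction. A test followed by $\mathcal C$ is a single operation from states on $V$ to states on $V$, with a classical outcome. Hence the actual bank only ever stores a state on $V$.

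Let $\rho_i$ and $\tilde\rho_i$ be the ideal and actual joint states of the register and the record of all outcomes, just after test $i$. The index $i=0$ refers to the initial preparation. By Step 2 and Lemma~\ref{lem:gentle}, $\|\mathcal C(\rho_i)-\rho_i\|_1\le2\sqrt\gamma+\gamma\le3\sqrt\gamma$. Let $\mathcal E_i$ consist of the shifts since the previous test, followed by ideal test $i$. Channels do not increase trace distance, so
\[\|\tilde\rho_i-\rho_i\|_1\le\|\mathcal C\mathcal E_i(\tilde\rho_{i-1})-\mathcal C\mathcal E_i(\rho_{i-1})\|_1+\|\mathcal C(\rho_i)-\rho_i\|_1\le\|\tilde\rho_{i-1}-\rho_{i-1}\|_1+3\sqrt\gamma.\]
After the last test, the distance is at most $3(T+1)\sqrt\gamma=\eta$. The ideal record is always correct, so the actual record is correct with probability at least $1-\eta$.
\end{proof}

\subsubsection{A Single Alarm in Doubly Logarithmic Space}

The second alarm is tested after every increment, yet it avoids the term $\log T$. It is needed only for the bounds with public randomness. Let $\ell=\lceil\ln m\rceil$.

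\begin{lemma}[Smooth Alarm]\label{lem:smooth}
There is an algorithm using $O(\log\log m)$ qubits that reads up to $m$ real increments and may ring after any of them. For every fixed sequence of increments, with partial sums $y_1,y_2,\dots$, and every time $t$:
\begin{enumerate}
\item if $|y_s|\le\ell$ for all $s\le t$, then it rings by time $t$ with probability at most $1/m$;
\item if $|y_t|\ge7\ell$, then it rings by time $t$ with probability at least $1-1/m$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in $L^2(\R)$. Define
\[\psi_0(u)=\pi^{-1/4}e^{-u^2/2},\qquad\kappa(u)=\exp\left(-e^{-5\ell}\cosh u\right),\qquad(A_\Delta\psi)(u)=\kappa(u)\,\psi(u-\Delta).\]
Each $A_\Delta$ is a contraction. For increments $\Delta_1,\Delta_2,\dots$, let $\psi_t=A_{\Delta_t}\psi_{t-1}$. Explicitly,
\begin{equation}\label{eq:psi}
\psi_t(u)=\psi_0(u-y_t)\prod_{s=1}^t\kappa(u-y_t+y_s).
\end{equation}

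\paragraph{Step 1: The norm of $\psi_t$.}
Let $Z$ have density $\psi_0^2$, so that $\Pr[|Z|>\ell]\le e^{-\ell^2}$. By~\eqref{eq:psi}, $\|\psi_t\|^2=\E\prod_{s\le t}\kappa(Z+y_s)^2$. We have $\kappa(u)^2\ge1-2m^{-3}$ for $|u|\le2\ell$, and $\kappa(u)^2\le e^{-m}$ for $|u|\ge6\ell$. In the two cases of the lemma, respectively, this gives
\begin{equation}\label{eq:survive}
\|\psi_t\|^2\ge1-e^{-\ell^2}-2m^{-2}\qquad\text{and}\qquad\|\psi_t\|^2\le e^{-\ell^2}+e^{-m}.
\end{equation}

\paragraph{Step 2: A small subspace.}
Formula~\eqref{eq:psi} defines an entire function. If $z=x+iv$ with $|v|\le1$, then $|\psi_0(z)|\le2$. Also $\operatorname{Re}\cosh z=\cosh x\cos v>0$, so $|\kappa(z)|\le1$. Hence $|\psi_t|\le2$ on this strip, whatever the number of factors in~\eqref{eq:psi}.

By Cauchy's estimate, the Taylor coefficients of $\psi_t$ at an integer $j$ have absolute value at most $2$. The Taylor polynomial of degree $D$ therefore has error at most $2^{1-D}$ on $[j-\frac12,j+\frac12)$. For $t\ge1$ and real $|u|\ge6\ell$, the factor with $s=t$ gives $|\psi_t(u)|\le e^{-m/2}\psi_0(u-y_t)$.

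Let $V$ be spanned by $\psi_0$ and the functions $u^d\,\mathbf 1_{[j-1/2,\,j+1/2)}(u)$, for integers $|j|\le6\ell$ and $0\le d\le D$. This space does not depend on the increments. For a suitable $D=O(\log m)$, every $\psi_t$ is within distance
\[2^{1-D}\sqrt{12\ell+1}+e^{-m/2}\le m^{-3}\]
of $V$, and $\dim V=O(\log^2m)$.

\paragraph{Step 3: The algorithm.}
Let $P$ be the projector onto $V$. The algorithm stores a state in $V$, initially $\psi_0$. On increment $\Delta$, it performs a two-outcome measurement in which the outcome ``silent'' has Kraus operator $PA_\Delta|_V$. Such a measurement exists because this operator is a contraction. On the other outcome, the algorithm rings and halts.

The probability of silence through time $t$ is $\|\tilde\psi_t\|^2$, where $\tilde\psi_0=\psi_0$ and $\tilde\psi_t=PA_{\Delta_t}\tilde\psi_{t-1}$. By Step 2,
\[\|\tilde\psi_t-\psi_t\|\le\|PA_{\Delta_t}(\tilde\psi_{t-1}-\psi_{t-1})\|+\|P\psi_t-\psi_t\|\le\|\tilde\psi_{t-1}-\psi_{t-1}\|+m^{-3}.\]
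Thus $\|\tilde\psi_t\|^2$ is within $2m^{-2}$ of $\|\psi_t\|^2$ for all $t\le m$. Both claims now follow from~\eqref{eq:survive}.
\end{proof}

\subsection{From Alarms to Norm Detectors}

\begin{definition}[Norm Detector]
An \emph{$(a,b)$-detector} with error $\eta$ reads an insertion-only stream of length at most $m$ and may stop after any item. Let $x$ be the frequency vector of the items that it reads, which is the whole stream if it never stops. On every stream, with probability at least $1-\eta$, both of the following hold: $\|x\|\le b$, and if the detector stops, then $\|x\|\ge a$.
\end{definition}

We first obtain a detector with a polylogarithmic gap. Let $R=\lceil\log m\rceil$.

\begin{lemma}[Coarse Detector]\label{lem:coarse}
For $W\ge2$ and $\eta\in(0,1/2]$, there is a $(W/R^2,W)$-detector with error $\eta$ that uses public randomness and $O(\log\frac1\eta+\log\log m)$ qubits.
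\end{lemma}
\begin{proof}
Run $J$ independent smooth alarms, each with its own public standard Gaussian vector $g$. On item $a$, give the alarm the increment $\beta g_a$, where $\beta=14\ell R/W$. Stop as soon as at least half of the alarms have rung.

Let $t^-\ge0$ be the last time with $\|f^{(t^-)}\|<W/R^2$. By Lemma~\ref{lem:max}, the partial sums of a given alarm leave $[-\ell,\ell]$ by time $t^-$ with probability at most $(196/R)^4\le1/R$. By Lemma~\ref{lem:smooth}, that alarm rings by time $t^-$ with probability at most $2/R$.

Let $t^+$ be the first time with $\|f^{(t^+)}\|\ge W/2$. If there is none, then $\|x\|\le W$ holds automatically. Otherwise $\|f^{(t^+)}\|\le W/2+1\le W$. The partial sum at time $t^+$ is Gaussian with standard deviation at least $7\ell R$, so it lies in $(-7\ell,7\ell)$ with probability at most $1/R$. Hence a given alarm is still silent after time $t^+$ with probability at most $2/R$.

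The detector can fail only if at least half of the alarms ring by time $t^-$, or at least half are silent after time $t^+$. By independence, this has probability at most $2\cdot2^J(2/R)^{J/2}\le2R^{-J/4}$. So it suffices to take $J=O(1+\log(1/\eta)/\log R)$. Each alarm uses $O(\log R)$ qubits, which gives the space bound.
\end{proof}

The bank reduces the gap to a constant. Fix $c_0=1/1000$.

\begin{proposition}[Fine Detector]\label{prop:fine}
For $W\ge2$ and $\eta\in(0,1/2]$, there is a $(c_0W,2W)$-detector with error $\eta$ that uses $O(\log\frac1\eta+\log n)$ qubits. With public randomness, $O(\log\frac1\eta+\log\log n)$ qubits suffice.
\end{proposition}
\begin{proof}
We choose the times at which to test, and then run a bank of alarms at those times.

\paragraph{Step 1: Choosing the test times.}
We will choose at most $T$ test times with the following property:
\begin{itemize}
\item[$(*)$] either some test time $t^+$ satisfies $W\le\|f^{(t^+)}\|\le2W$, or the whole stream has norm at most $2W$.
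\end{itemize}
Without public randomness, we test after every item and take $T=m$. Then $(*)$ holds, because one item increases the norm by at most $1$.

With public randomness, we take $T=R^4$. Run the coarse detector with error $\eta/(4T)$. Whenever it stops, declare a test time and restart it on the rest of the stream with fresh randomness, for at most $T$ runs in total. With probability at least $1-\eta/4$, none of these runs fails. In that case each run reads a piece of norm at most $W$, and each run that stops reads a piece of norm at least $W/R^2$.

If the norm is at least $W$ at some test time, then at the first such time it is at most $2W$, by the triangle inequality. Otherwise there are fewer than $T$ test times, since by~\eqref{eq:super} the squared norm after $T$ of them would be at least $TW^2/R^4=W^2$. The last run then reads to the end of the stream, and the whole stream has norm at most $2W$. So $(*)$ holds in both cases.

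The test times are independent of everything below. We condition on them and assume $(*)$.

\paragraph{Step 2: Running the bank.}
Let $g^1,\dots,g^K$ be a $\mathcal G_{1024}$-walk, where $K=\Theta(\log\frac1\eta)$ with a large enough constant. Use Lemma~\ref{lem:bank}, with error $\eta/4$, to follow the vector with coordinates $y_j=\ip{g^j}{f^{(t)}}/W$ modulo $2\pi$. Stop at the first test by which at least $K/9$ alarms have rung.

The bank takes $O(K+\log(T/\eta))$ qubits. Without public randomness, we also store the walk in $O(\log n+K)$ bits. With public randomness, the coarse detector and the count of its runs take $O(\log\frac1\eta+\log\log m)$ qubits. Both space bounds follow.

\paragraph{Step 3: Correctness.}
Let $t^-\ge0$ be the last time with $\|f^{(t^-)}\|<c_0W$. Call a vector $g$ \emph{early} if $|\ip g{f^{(t)}}|>\alpha W$ for some $t\le t^-$. By Lemma~\ref{lem:max}, a sample from $\mathcal G_{1024}$ is early with probability at most $(14c_0/\alpha)^4<1/18$.

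If $t^+$ exists, let $u=f^{(t^+)}/W$ and call $g$ \emph{far} if $|\ip gu|_\T>3\alpha$. Let $\lambda$ be the probability that a sample is far. We have $1\le\|u\|\le2$ and $\cos3\alpha\ge0.99$, so Lemma~\ref{lem:gauss} gives
\[0.99(1-\lambda)-\lambda\le\E\cos\ip gu\le e^{-1/2}+\frac{16}{1024}\le0.63.\]
Hence $\lambda>1/6$.

Apply Lemma~\ref{lem:walk} with $\theta=1/18$. With probability at least $1-\eta/2$, fewer than $K/9$ of the vectors $g^j$ are early and, if $t^+$ exists, more than $K/9$ are far. Fix such a walk. The sequence of bank operations is now fixed, so the run is correct with probability at least $1-\eta/4$. In a correct run, only alarms with early vectors ring by time $t^-$, and all alarms with far vectors ring by time $t^+$. Thus the detector does not stop by time $t^-$, and it does stop by time $t^+$ if $t^+$ exists. Together with $(*)$, this proves the proposition.
\end{proof}

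\subsection{\texorpdfstring{$F_2$}{F2} Estimation via Phase Fingerprints}

\subsubsection{Inner Products from Fingerprints}

\begin{definition}[Phase Fingerprint]
Let $g^1,\dots,g^N$ be a $\mathcal G_B$-walk. A \emph{fingerprint} of $u\in\R^n$ is a sequence of complex random variables $z_1,\dots,z_N$ with $|z_r|\le\sqrt2$ that, given the walk, are independent with means $e^{i\ip{g^r}u}$.
\end{definition}

Two copies of the qubit $(\ket0+e^{i\varphi}\ket1)/\sqrt2$ yield one entry. Measure the Pauli observable $X$ on one copy and $Y$ on the other. The outcomes $x,y\in\{\pm1\}$ have means $\cos\varphi$ and $\sin\varphi$. So $z=x+iy$ has mean $e^{i\varphi}$ and takes two bits to store.

\begin{lemma}\label{lem:fingerprint}
Let $\|u\|,\|v\|\le1$ and $\theta\ge1/B$. From a fingerprint of $u$ of length $N$, one can estimate $\|u\|^2$. From fingerprints of $u$ and $v$ that use the same walk and are independent given the walk, one can estimate $\ip uv$. Each estimate has additive error $O(\theta)$, except with probability $12e^{-\Omega(\theta^2N)}$.
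\end{lemma}
\begin{proof}
Let $z$ and $z'$ be the fingerprints, and let $A=\frac1N\sum_r\operatorname{Re}(z_r\overline{z'_r})$. Given the walk, the summands are independent, lie in $[-2,2]$, and have means $\cos\ip{g^r}{u-v}$. Hoeffding's inequality, Lemma~\ref{lem:walk}, and Lemma~\ref{lem:gauss} give
\[\left|A-e^{-\|u-v\|^2/2}\right|\le\theta+\theta+\frac{16}B\le18\theta,\]
except with probability $4e^{-\Omega(\theta^2N)}$. The number $e^{-\|u-v\|^2/2}$ lies in $[e^{-2},1]$, where the function $-2\ln x$ is $2e^2$-Lipschitz. Clipping $A$ to this interval and applying the function gives $\|u-v\|^2\pm O(\theta)$.

The all-ones sequence is a fingerprint of the zero vector, so the same method estimates $\|u\|^2$ and $\|v\|^2$. Finally, $2\ip uv=\|u\|^2+\|v\|^2-\|u-v\|^2$.
\end{proof}

\subsubsection{The Algorithm and Its Analysis}

For a sufficiently large constant $C$, set
\[N=\lceil Ck\rceil,\qquad N_j=\lceil2^{-j/2}N\rceil,\qquad B=\lceil1/\eps\rceil,\qquad J=\lceil\log(1/\eps)\rceil,\qquad E_{\max}=\lceil\log(m/c_0)\rceil+1.\]
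The algorithm draws one $\mathcal G_B$-walk $g^1,\dots,g^N$, whose description is its \emph{seed}. It then processes the stream in epochs $e=1,2,\dots$, each of which works as follows.
\begin{enumerate}
\item Start a fine detector with $W=2^e$, error $\delta/(4E_{\max})$, and fresh randomness. For each $r\in[N]$, prepare two qubits in the state $(\ket0+\ket1)/\sqrt2$.
\item On item $a$, multiply the amplitude of $\ket1$ by $\exp(ig^r_a/2^{e+1})$ in both qubits of each pair $r$. Then pass the item to the detector.
\item When the detector stops or the stream ends, measure the pairs. This gives a fingerprint of $x_e/2^{e+1}$, where $x_e$ is the frequency vector of the epoch.
\item For each $j\le J$, keep only the first $N_j$ entries of the fingerprint of epoch $e-j$. Discard all older fingerprints. If the detector stopped, begin epoch $e+1$.
\end{enumerate}
The algorithm aborts if it would need more than $E_{\max}$ epochs. Let $E$ be the index of the last epoch, which may contain no items. The \emph{summary} consists of $E$ and the retained fingerprints, together with the seed if it is not public. One more bit records whether the stream is empty, so we may assume $f\ne0$.

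\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:main}, \ref{thm:public}, and~\ref{thm:ip}]
We prove the guarantees with error $O(\eps)$. Dividing $\eps$ by a constant then gives the stated results.

\paragraph{Step 1: The scale is correct.}
With probability at least $1-\delta/4$, none of the at most $E_{\max}$ detectors fails. Condition on epoch boundaries for which this holds. The boundaries are independent of the walk. Given the boundaries and the walk, different epochs have independent fingerprints, because each epoch starts with freshly prepared qubits.

Every epoch satisfies $\|x_e\|\le2^{e+1}$, and every epoch whose detector stops satisfies $\|x_e\|\ge c_02^e$. Since $c_02^{E_{\max}}>m$, the algorithm does not abort. Let $u_j=x_{E-j}/2^{E-j+1}$ for $0\le j<E$. Then
\begin{equation}\label{eq:decomp}
f=2^{E+1}\sum_{j<E}2^{-j}u_j,\qquad\|u_j\|\le1,\qquad\|f\|\ge c_02^{E-1}.
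\end{equation}
For $E\ge2$, the last inequality holds because $f\ge x_{E-1}\ge0$ coordinatewise. For $E=1$, it holds because $\|f\|\ge1$.

\paragraph{Step 2: The estimate.}
By~\eqref{eq:decomp},
\[F_2=4^{E+1}\sum_{j,j'<E}2^{-j-j'}\ip{u_j}{u_{j'}}.\]
Omit the terms with $\max(j,j')>J$. For a remaining term, let $h=\max(j,j')$. Both fingerprints have at least $N_h$ entries. Estimate the inner product from their first $N_h$ entries, using Lemma~\ref{lem:fingerprint} with $\theta_h=\eps2^{h/2}$. When $j=j'$, use the estimate of the squared norm. Let $\hat F_2$ be the resulting sum.

We have $\theta_h^2N_h\ge C2^{h/2}\log\frac1\delta$, and at most $2h+1$ pairs have maximum $h$. For large $C$, the probability that any of the estimates fails is therefore at most
\[\sum_{h\ge0}12(2h+1)\,\delta^{\Omega(C2^{h/2})}\le\frac\delta2.\]
If none fails, then $\theta_h\le\eps2^{(j+j')/2}$ and $2^{-J}\le\eps$ give
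\[|\hat F_2-F_2|\le4^{E+1}\left(O(\eps)\sum_{j,j'\ge0}2^{-(j+j')/2}+\sum_{\max(j,j')>J}2^{-j-j'}\right)=O(\eps4^E).\]
By~\eqref{eq:decomp}, this is $O(\eps F_2)$.

\paragraph{Step 3: Space.}
The phase counters use $2N$ qubits. The fingerprints use $O(\sum_{j\le J}N_j)=O(N+J)=O(k)$ bits, and the epoch index uses $O(\log\log n)$ bits. Only one detector runs at a time.

Without public randomness, the walk uses $O(B+N+\log n)$ bits and the detector uses $O(\log\frac1\delta+\log n)$ qubits. The total is $O(k+\log n)$. With public randomness, the walk is free and the detector uses $O(\log\frac1\delta+\log\log n)$ qubits. Fresh parts of the public string are addressed by the epoch index and the count of coarse runs, both of which are already stored. The total is $O(k+\log\log n)$.

\paragraph{Step 4: Inner products.}
Suppose that $v$ is the frequency vector of a second stream, summarized with the same walk. With probability at least $1-\delta/4$, it has a decomposition of the form~\eqref{eq:decomp}, with last epoch $E'$. Expand $\ip fv$ over pairs of epochs and repeat Step 2. The error is $O(\eps2^{E+E'})=O(\eps\|f\|\|v\|)$, and the total failure probability is at most $\delta$.

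If $v\ne0$ is given explicitly, then $z'_r=e^{i\ip{g^r}v/\|v\|}$ is a fingerprint of $v/\|v\|$. The same calculation, with a single term for $v$, gives error $O(\eps2^E\|v\|)=O(\eps\|f\|\|v\|)$. For point queries, replace $\delta$ by $\delta/n$ and take a union bound over the standard basis vectors.
\end{proof}

\section{Matching Lower Bounds}

The lower bounds adapt known reductions to quantum memory. We use the following code.

\begin{lemma}\label{lem:code}
For every integer $b\ge1$, there is a set $\mathcal Z_b\subseteq\{0,1\}^{16b}$ of $2^b$ vectors of weight $b$, with $\ip z{z'}\le b/2$ for all distinct $z,z'\in\mathcal Z_b$.
\end{lemma}
\begin{proof}
A word in $[16]^b$ agrees in more than $b/2$ positions with at most $2^b16^{b/2}=8^b$ words, itself included. Greedy selection thus gives $2^b$ words, any two of which agree in at most $b/2$ positions. Replace each symbol by the corresponding standard basis vector of $\R^{16}$.
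\end{proof}

\subsection{Dependence on the Accuracy and Failure Probability}

The next reduction treats both kinds of streams. It follows the use of geometrically weighted layers in~\cite{KNW10} and of indexing over a large alphabet in~\cite{JW13}. The quantum union bound lets the receiver try every candidate symbol on a single copy of the message.

\begin{lemma}\label{lem:layers}
Let $\eps,\delta\le1/200$, and let $L\ge1$ be an integer with $kL\le n$ and $2^Lk\le m$. Every quantum algorithm for $F_2$ estimation on streams with deletions uses $\Omega(kL)$ qubits, even with public randomness. For $L=1$, this also holds for insertion-only streams.
\end{lemma}
\begin{proof}
Let $s=\lfloor\frac1{11\eps}\rfloor$ and $b=\lfloor\log\frac1{40\delta}\rfloor\ge2$. Then $s^2b=\Theta(k)$ and $s^2b\le k/121$. Reserve disjoint blocks of $16b$ coordinates, indexed by pairs $(l,j)$ with $0\le l<L$ and $j\in[s^2]$. We call $l$ the layer of the block.

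Alice has independent uniform codewords $X_{l,j}\in\mathcal Z_b$. She inserts $2^lX_{l,j}$ into each block $(l,j)$ and sends the memory of the algorithm to Bob. Bob knows the codewords in all layers above $l$ and wants to recover $X_{l,j}$.

To test a candidate $z\in\mathcal Z_b$, Bob deletes the layers above $l$ and inserts $2^lsz$ into block $(l,j)$. If $L=1$, there is nothing to delete. The whole stream has length at most $3\cdot2^Ls^2b\le m$, and
\[F_2=s^2b\sum_{l'\le l}4^{l'}+4^ls^2b+2\cdot4^ls\,\ip{X_{l,j}}z\le5\cdot4^ls^2b.\]
Bob knows the first two terms. The third equals $2\cdot4^lsb$ if $z=X_{l,j}$, and is at most $4^lsb$ otherwise. Since $\eps F_2<4^lsb/2$, the output of the algorithm decides whether $z=X_{l,j}$ with error probability at most $\delta$.

Each such test is a two-outcome measurement on Alice's message. It becomes projective once we give it its own ancilla register. Bob applies all $2^b$ tests in sequence. Apply Lemma~\ref{lem:union} for each public string and average. All outcomes are correct, and Bob learns $X_{l,j}$, except with probability $4\cdot2^b\delta\le1/10$. Order the codewords by decreasing layer. Lemma~\ref{lem:rac} then shows that the memory has at least $Ls^2(0.9b-1)=\Omega(kL)$ qubits.
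\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turnstile}]
Apply Lemma~\ref{lem:layers} with $L=\lfloor\log n\rfloor$, noting that $2^Lk\le n^2\le m$. The AMS sketch~\cite{AMS99} gives the upper bound.
\end{proof}

\subsection{Dependence on the Universe Size}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Lemma~\ref{lem:layers} with $L=1$ gives $S=\Omega(k)$. For the other term we use the usual reduction from equality~\cite{AMS99,Mon16}. Let $b=\lfloor n/16\rfloor$, and let $\rho_z$ be the memory state after inserting $z\in\mathcal Z_b$. Appending $z$ to the stream for $z$ gives $F_2=4b$. Appending it to the stream for any $z'\ne z$ gives $F_2\le3b$. The algorithm distinguishes these cases, so $\|\rho_z-\rho_{z'}\|_1\ge2(1-2\delta)\ge1$.

The states lie in the unit ball of the trace norm on Hermitian matrices, a real space of dimension $4^S$. By comparing volumes, this ball contains at most $3^{4^S}$ points at pairwise distance at least $1$. Hence $2^b\le3^{4^S}$, and $S\ge\frac12\log n-O(1)$.
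\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{thm:public}]
Again Lemma~\ref{lem:layers} gives $\Omega(k)$. Let $d=\lfloor\log n\rfloor$. For $0\le j\le d$, consider a stream with $2^{d-j}$ distinct items, each of frequency $2^j$. These streams have equal length, and their second moments are $2^{d+j}$. The output therefore identifies $j$. Lemma~\ref{lem:rac} with $N=1$ gives $S\ge0.9\log(d+1)-1=\Omega(\log\log n)$.

Now suppose that a classical algorithm with public randomness uses $S$ bits. We apply Newman's argument~\cite{New91}. There are at most $n^{m+1}$ streams. By Hoeffding's inequality and a union bound, there is a list of $O(m\log n)$ public strings such that a random member gives failure probability at most $1/3$ on every stream. Storing an index into the list removes the public randomness at a cost of $O(\log n)$ bits. The lower bound of~\cite{BZ25} allows arbitrary transition functions, so it applies to the resulting algorithm on streams of length $n^{\Omega(1)}$. For constant $\eps$, it gives $S+O(\log n)=\Omega(\eps^{-2}\log n)$, where the implied constants do not depend on $\eps$. For small enough $\eps$, this forces $S=\Omega(\log n)$.
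\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:ip}]
Let $f$ be the indicator vector of a uniformly random subset of $[n]$ of size $s=\lfloor\frac1{5\eps^2}\rfloor$. Since $\eps\|f\|<1/2$, rounding the estimates of all coordinates recovers the subset. By Lemma~\ref{lem:rac} and $s\le n^{0.98}$, the space is at least $0.9\log\binom ns-1=\Omega\left(\frac1{\eps^2}\log n\right)$.
\end{proof}

\end{document}
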